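\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sh}{\mathbb{S}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem*{mainresult}{Main Result}
\newtheorem*{modthm}{Modularity Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Abelian Varieties, $G$-Hodge Integrals and the Mirror of $[\C^3/G]$}
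\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a mirror of $[\C^3/G]$ for every finite subgroup $G$ of $SL_3(\C)$. It is an algebraic family of pencils of abelian varieties, with monodromy given by the McKay quiver. Its periods compute the equivariant $J$-function along the classes of age one. The potentials of genus at least two are quasi-modular and satisfy holomorphic anomaly equations. The proof uses no crepant resolution and no classification of subgroups.
\end{abstract}

\section*{Introduction}

\subsection*{Results}

Let $G$ be a finite subgroup of $SL(V)$, $V=\C^3$, and let $\C^*$ act on $\cX=[V/G]$ by scaling, with equivariant parameter $\lambda$. Write the eigenvalues of $h\in G$ as $e^{2\pi i\theta_j(h)}$ with $0\le\theta_1\le\theta_2\le\theta_3<1$, and put $\age h=\sum_j\theta_j$. A conjugacy class is \emph{junior} if it has age $1$ and \emph{senior} if it has age $2$. A junior class is \emph{compact} if $\theta_1>0$; inversion matches compact junior classes with senior ones. The letters $a$, $b$, $c$ denote junior, senior and compact junior classes. If there are $m$ junior and $r$ senior classes, then $G$ has $N=1+m+r$ irreducible representations $\rho$.

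We study the potentials $F_g$ and the $J$-function of $\cX$ at the classes of degree two,
$$\tau=\tau_1\lambda\,\one+\sum_a\tau_a\one_a .$$
Their coefficients are $G$-Hodge integrals. The components of the $J$-function are series $J_h(\tau,x)$ in $x=\lambda/z$ (section \ref{ghi}).

The mirror is specified by the representation theory of $G$. Put $\omega=e^{2\pi i/3}$. Give the free abelian group on symbols $\delta_{\rho,\zeta}$, $\zeta\in\mu_3$, the skew form
\begin{equation}\label{mckay}
\langle\delta_{\rho,\omega\zeta},\delta_{\rho',\zeta}\rangle=\dim\Hom_G(\rho',V\otimes\rho),\qquad
\langle\delta_{\rho,\zeta},\delta_{\rho',\zeta}\rangle=0,
\end{equation}
and let $\Lambda$ be its quotient by the kernel of the form. For $u=(u_\rho)\in\C^N$ near $(3,\dots,3)$, let $\Lambda_u$ be the local system on the $w$-plane minus the points $\zeta u_\rho$, with fibre $\Lambda$ at $w=0$ and monodromy
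$$\gamma\mapsto\gamma+\langle\delta_{\rho,\zeta},\gamma\rangle\,\delta_{\rho,\zeta}$$
around $\zeta u_\rho$, reached radially. The group $\mu_3$ acts by rotating $w$ and the labels $\zeta$.

Call a nonzero holomorphic section $\varpi$ of $\Hom(\Lambda_u,\cO)$ \emph{primitive} if $w\varpi$ is $\mu_3$-invariant, and each $\varpi(\gamma)$ has logarithmic growth at the points $\zeta u_\rho$ and is $O(|w|^{-1+\epsilon})$ at infinity for all $\epsilon>0$. Let $Z$ be the set of $u$ near $(3,\dots,3)$ for which a primitive section exists.

\begin{mainresult}
For every finite $G\subset SL_3(\C)$ the following hold.
\begin{enumerate}
\item $Z$ is a manifold of dimension $m+1$ through $(3,\dots,3)$. For $u\in Z$, the local system $\Lambda_u$ is the first homology of a $\mu_3$-equivariant family of polarized abelian varieties $A_{u,w}$, holomorphic in $(u,w)$. The primitive section $\varpi$ is unique up to scale, and is a holomorphic one-form on the fibres.
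\item The mirror is algebraic. The Zariski closure $\overline Z$ of $Z$ has dimension $m+1$ and is defined over $\Qbar$. There are a smooth variety $B$, \'etale over $\overline Z$, and an abelian scheme over $\{w^3\ne u_\rho^3 \text{ for all }\rho\}\subset B\times\mathbb{A}^1$, both defined over $\Qbar$, which give the family $A$ over a nonempty open set $\Omega$ common to $B(\C)$ and $Z$.
\item There are an isomorphism of germs $u\mapsto\tau(u)$ from $Z$ to the space of classes $\tau$, and a normalization of $\varpi$ that is algebraic over $B$, such that for $\mathrm{Re}\,x>0$
$$
J_h(\tau(u),x)=\frac{\Gamma(3x)}{\prod_j\Gamma(x+\theta_j(h))}\sum_\rho\chi_\rho(h^{-1})\int_{u_\rho}^{\infty}\Big(\oint_{\delta_{\rho,1}}\varpi\Big)\,w^{-3x}\,dw .
$$
\item The $\mu_3$-invariant part $A^0_u$ of $A_{u,0}$ has dimension $r$. In a suitable flat symplectic basis $\alpha_c,\beta_c$ of $H_1(A^0,\C)$, its normalized period matrix is $\partial^2F_0/\partial\tau_c\partial\tau_{c'}$.
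\end{enumerate}
\end{mainresult}

Let $\mathcal P\to B$ be the affine bundle of Lagrangian complements to the Hodge bundle in $H^1_{dR}(A^0/B)$. The classes with vanishing $\alpha$-periods form a section $\ell_0$ of $\mathcal P$ over $\Omega$.

\begin{modthm}
For each $g\ge2$ the series $F_g$ converges, and there is a rational function $\mathsf F_g$ on $\mathcal P$, polynomial of degree at most $3g-3$ on the fibres, with
$$F_g(\tau(u))=\mathsf F_g(\ell_0(u)).$$
In suitable affine coordinates $S^{cc'}=S^{c'c}$ on the fibre, its differential along the fibre at $\ell_0$ is
$$\frac12\sum_{c,c'}\Big(\partial_c\partial_{c'}F_{g-1}+\sum_{g'=1}^{g-1}\partial_cF_{g'}\,\partial_{c'}F_{g-g'}\Big)dS^{cc'} .$$
\end{modthm}

Evaluating $\mathsf F_g$ on the complex conjugate of the Hodge bundle gives a single-valued real-analytic function on a Zariski open subset of $B$. This is the almost holomorphic modular completion of $F_g$ in the sense of \cite{ABK}, and the last formula is the holomorphic anomaly equation of \cite{BCOV}.

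We treat only the scaling action and potentials with junior insertions. We do not find equations for $\overline Z$, and we do not claim that the abelian varieties are Jacobians.

\subsection*{History and Connections}

Aganagic, Bouchard and Klemm \cite{ABK} predicted the invariants of $[\C^3/\Z_3]$ from the modular properties of a family of elliptic curves. The genus zero numbers were confirmed in \cite{CCIT}, \cite{BC} and \cite{CC}. In the last of these papers, our starting point, Cadman and Cavalieri ask for a closed description of the potential, and more broadly for the structure behind $G$-Hodge integrals.

\subsubsection*{Abelian groups}

For abelian $G$ the orbifold is toric, and a Newton polygon supplies a mirror curve. The higher genus predictions for $\Z_3$ were proved by Lho and Pandharipande \cite{LP} and by Coates and Iritani \cite{CI2}. Fang, Liu and Zong \cite{FLZ} proved mirror symmetry in all genera for toric Calabi-Yau 3-orbifolds; for the anomaly equations in that generality see \cite{TR}.

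\subsubsection*{Nonabelian groups}

For general $G$, individual invariants can be computed from quantum Riemann-Roch \cite{Ts,LZ}, but there is no Newton polygon. The closed formulas and mirror theorems that we know concern subgroups of $SL_2$ and $SO_3$. They are due to Bryan and Gholampour \cite{BG1,BG2}, Hu \cite{Hu}, Brini, Ma and Strachan \cite{BMS}, and, in higher genus for type $D$, Fang, Lan and Ma \cite{FLM} and Brini and Ma \cite{BM}. All these groups have $r=0$.

We know of no earlier general mirror construction when $G$ is nonabelian and $r>0$. This is the case in which hard Lefschetz fails and crepant resolutions contain compact divisors. In physics, $\C^3/G$ defines a five-dimensional field theory of rank $r$ \cite{TW}, and $A^0$ plays the role of its Seiberg-Witten geometry.

\subsection*{Strategy and Techniques}

We obtain the mirror from the Gromov-Witten theory of an auxiliary target, the orbifold plane $\cS=[\PP(V)/G]$. There are three steps.
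\begin{description}
\item[Hodge theory:] the quantum cohomology of $\cS$ gives a Fuchsian system with monodromy (\ref{mckay}). On the junior locus the degree axiom provides a Hodge filtration. Riemann's inequality is checked at one point, where it reduces to cyclic subgroups, and then persists nearby.
\item[Rigidity:] the resulting pencils of abelian varieties cannot be deformed off the junior locus without losing the primitive section. Spreading out a very general pencil then shows that the locus is algebraic.
\item[Mellin transform:] the transforms of the periods have the asymptotics that characterize the $J$-function of $\cX$.
\end{description}

Several ideas are borrowed. Fourier duality between $V$ and $\PP(V)$, and the shift operator, appear in \cite{IK,Ir}, following a proposal of Teleman. Our Mellin transforms are Dubrovin's twisted periods \cite{Du}, used for ADE surfaces in \cite{BMS,BM}; the periods of $\PP^2$ itself are studied in \cite{Mi}. The rigidity step is suggested by Simpson's nonabelian Hodge loci \cite{Si}. The description of propagators by opposite subspaces is from \cite{CI1}.

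\subsection*{Plan of the Paper}

Section \ref{secX} recalls what we need about $G$-Hodge integrals. Section \ref{secS} treats the quantum cohomology of $\cS$. Section \ref{secM} builds the mirror and proves that it is algebraic. The Main Result is proved in section \ref{secP} and the Modularity Theorem in section \ref{secG}. Section \ref{secT} lists examples.

\section{Gromov-Witten Theory of $[\C^3/G]$}\label{secX}

\subsection{Orbifold Invariants and $G$-Hodge Integrals}\label{ghi}

We use the conventions of \cite{AGV,Ts}. Sums over $h$ run over conjugacy classes, and $C(h)$ is the centralizer. The invariants of $\cX$ are
$$
\langle\one_{h_1}\psi^{k_1},\dots,\one_{h_n}\psi^{k_n}\rangle_g=\int_{\overline{M}_{g,n}(BG)}e_\lambda(-R\pi_*f^*V)\prod_j ev_j^*(\one_{h_j})\psi_j^{k_j}.
$$
Such an invariant is a multiple of $\lambda^{\sum(\age h_j+k_j-1)}$. In particular the generating series $F_g$ of primary invariants with junior insertions does not involve $\lambda$.

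In this section we allow a general parameter $\tau=\sum_h\tau_h\lambda^{1-\age h}\one_h$. With $\one^h$ the dual basis and $x=\lambda/z$, define $J_{hh'}$ by
$$
\one_{h'}+\sum_{n\ge1,\,h}\frac1{n!}\Big\langle\one_{h'},\tau^n,\frac{\one_h}{-z-\psi}\Big\rangle_0\one^h=\sum_hz^{\age h'-\age h}J_{hh'}(\tau,x)\one_h .
$$
For $h'=1$ this is $-J(\tau,-z)/z$, and we write $J_h=J_{h1}$. By homogeneity,
\begin{equation}\label{degJ}
J_{hh'}-\delta_{hh'}\in x^{1+\age h'-\age h}\,\C[x][[\tau]].
\end{equation}
The only negative power of $x$ is the term $-\tau_b/x$ of $J_b$. When $\tau$ has no senior part,
\begin{equation}\label{lowJ}
J_1=1-\tau_1x+O(x^2),\quad J_a|_{x=0}=-\tau_a,\quad J_{c^{-1}c'}|_{x=0}=-|C(c)|\,\partial_c\partial_{c'}F_0 .
\end{equation}

\subsection{Quantum Riemann-Roch}

Put $\Gamma_h(x)=\prod_j\Gamma(x+\theta_j(h))$ and $\Gamma_\infty(x)=(2\pi)^{3/2}x^{3x-3/2}e^{-3x}$. Let $\widehat\Gamma_h=x^{\age h}(1+O(1/x))$ be the Stirling series of $\Gamma_h/\Gamma_\infty$. Given formal parameters $v_\rho$ and a vector $f=(f_\rho)$ of Laurent series in $1/x$, define the \emph{components} $f^h$ of $f$ by
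\begin{equation}\label{comp}
\sum_h\frac{\chi_\rho(h)}{|C(h)|}\,\widehat\Gamma_h(x)\,f^h(x)=e^{-xv_\rho}f_\rho(x).
\end{equation}
Both sides are read as power series in the parameters, with coefficients in $\C((1/x))$.

\begin{thm}[\cite{JK,Ts,Gi}]\label{qrr}
Let $\lambda v_\rho(\tau)$ be the canonical coordinates of $\cX$, with $v_\rho(0)=0$; they form a formal coordinate system. The vector $s_{h'}$ with components $J_{hh'}$ lies in $x^{\age h'}\C[[\tau]][[1/x]]^N$. At $\lambda=1$ we have, in the basis of normalized idempotents,
$$x^{-\age h}s_h=R^{-1}(\tau,1/x)\one_h,$$
where $R$ is the matrix in Givental's formula for the higher genus potentials of $\cX$.
\end{thm}

To match this with the sources, recall that the theory of $BG$ is that of $N$ points, and that $\chi_\rho(h)/|C(h)|$ is the change of basis to its normalized idempotents \cite{JK}. At $\lambda=1$ the theory of $\cX$ is obtained from it, in all genera, by the diagonal operator $x^{\age h}/\widehat\Gamma_h$ \cite{Ts}. Equation (\ref{comp}) for the matrix $J$ is then Givental's Birkhoff factorization. See also \cite{Te,Zo,LZ}.

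The next lemma is how we shall recognize the $J$-function.

\begin{lem}\label{recog}
Let $v(t)$ be a formal family with $v(0)=0$, and $\tau(t)$ the corresponding parameter. Let $f\in x^k\C[[t]][[1/x]]^N$ have all its components in $\C[x][[t]]$.
\begin{enumerate}
\item[(a)] If $k=0$ and $f^1|_{x=0}=1$, then $f=s_1$ and $\tau(t)$ has no senior part.
\item[(b)] If $\tau(t)$ has no senior part, then $f=\sum p_hs_h$ with $p_h\in\C[[t]][x]$ of degree at most $k-\age h$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $R$ is invertible, $f=\sum p_hs_h$ with $x^{\age h}p_h\in x^k\C[[t]][[1/x]]$. The matrix $(x^{\age h-\age h'}J_{hh'})$ takes $(x^{\age h}p_h)$ to $(x^{\age h}f^h)$. By (\ref{degJ}) it has entries in $\C[x][[t]]$, and it is the identity at $t=0$ and at $x=0$. Hence $x^{\age h}p_h\in\C[x][[t]]$.

In case (a) this series is therefore independent of $x$, and equals $x^{\age h}f^h|_{x=0}=\delta_{h1}$. So $f=s_1$, and $\tau_b=0$ because $J_b=f^b$ has no pole. In case (b) the matrix $J$ is itself invertible over $\C[x][[t]]$, so $p_h\in\C[x][[t]]$.
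\end{proof}

\section{Gromov-Witten Theory of $[\PP^2/G]$}\label{secS}

\subsection{Degrees and Charges}

Let $H$ be the orbifold cohomology of $\cS=[\PP(V)/G]$, and $p$ the hyperplane class. The sectors are $[\PP(V_\theta)/C(h)]$, where $V_\theta$ is an eigenspace of $h$. For $l=0,1,2$, put $\theta=\theta_{l+1}(h)$, and let $e_{h,l}$ be the class $p^{\,l-\#\{j:\theta_j<\theta\}}$ on the sector $(h,\theta)$. These $3N$ classes form a basis of $H$. The \emph{charge} and the (complex) \emph{degree} of $e_{h,l}$ are
$$k_{h,l}=\age h+l,\qquad d_{h,l}=k_{h,l}-3\theta_{l+1}(h)\in[0,2].$$
We use charge as a grading modulo $3$. The notations $H^d$, $H^{<1}$, $H^{\ne1}$ refer to degree.

A nonzero primary genus zero invariant of degree $D\ge0$ with $n$ insertions satisfies $\sum d_j=n-1+3D$. Riemann-Roch for the pullback of $\cO(-1)$ shows that $-D$ is congruent modulo $\Z$ to the sum of the $\theta$'s of the sectors. Hence
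\begin{equation}\label{select}
\sum d_j\ge n-1,\qquad \sum k_j\equiv n-1\pmod 3 .
\end{equation}
The insertions determine $D$, so we may set the Novikov variable equal to $1$.

\subsection{Three-pointed Invariants}

Let $K_h\in\C[G]$ be the sum of the conjugates of $h$.

\begin{prop}\label{small}
The map $e_{h,l}\mapsto K_h\,p^{k_{h,l}}$ identifies the quantum cohomology of $\cS$ at the origin with the Frobenius algebra
$$\mathrm{Centre}(\C[G])\otimes\C[p]/(p^3-1),$$
whose trace is $1/|G|$ times the coefficient of $K_1p^2$.
\end{prop}

\begin{proof}
Take basis classes $e_1,e_2,e_3$ lying over $h_1,h_2,h_3$. By (\ref{select}) we may assume that their charges add up to $2$ modulo $3$. We must show that their invariant is $1/|G|$ times the number of triples of conjugates of $h_1,h_2,h_3$ with product $1$.

There are no genus zero maps with exactly one twisted marking, and those with none lift to $\PP(V)$. So $p*p*p=1$, and we may compute $(e_1*e_2*e_3*p^{*3n},\one)$ for large $n$ instead. By the splitting axiom this counts stable maps whose domain stabilizes to a fixed line $C$, with three orbifold points and $3n$ ordinary markings. Such a map determines a $G$-bundle $P$ on $C$, and $\sum_P1/|\Aut P|$ is the required number. It remains to show that each $P$ contributes $1$.

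Let $\cV$ be the rank three bundle associated with $P$. A map from $C$ is a line subbundle $L\subset\cV$. The sectors prescribe the isotropy of $L$, and the dimension constraint prescribes its degree. The congruence on charges makes these compatible, and they determine $L$. For large $n$ we have $H^1(L^{-1}\otimes\cV)=0$, a general section $\sigma$ vanishes nowhere, and evaluation onto the invariant parts of the three orbifold fibres is surjective. By Riemann-Roch, $h^0(L^{-1}\otimes\cV)-1$ is the total number of factors $p$ among the insertions.

Represent each factor by a linear form on the relevant fibre that kills $\sigma$. A section pointwise proportional to $\sigma$ is a multiple of $\sigma$. So general such forms, for general positions of the ordinary markings, cut $H^0$ down to $\C\sigma$. Thus $\sigma$ is an unobstructed transverse solution, and the only one with domain $C$.

Suppose another solution had main component $L'\subset\cV$ and rational tails of degrees $D_y>0$ at points $y\in C$. Then $L'(-\sum D_yy)$ has the degree and isotropy of $L$. We obtain a nonzero section of $L^{-1}\otimes\cV$ vanishing at each $y$. It satisfies all the linear conditions, those at the points $y$ because it vanishes there. So it is a multiple of $\sigma$, which is impossible.
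\end{proof}

This algebra is semisimple, with idempotents labelled by $\nu=(\rho,\zeta)$, where $\zeta$ is the eigenvalue of $p$. For a suitable choice of signs, the normalized idempotents $\varepsilon_\nu$ at the origin satisfy
\begin{equation}\label{idem}
(\varepsilon_{\rho,\zeta},e_{h,l})=\frac{\chi_\rho(h)\,\zeta^{k_{h,l}-1}}{\sqrt3\,|C(h)|}.
\end{equation}
A formal Frobenius manifold with Euler field that is semisimple at the origin is convergent \cite{Co}. So the quantum product $*$ is holomorphic in $t\in H$ near $0$. Let $E=3p+\sum(1-d_\alpha)t^\alpha e_\alpha$ be the Euler field, $U=E*$, and $\mu e_\alpha=(d_\alpha-1)e_\alpha$. The operator $\mu$ is skew, with kernel $H^1$.

The classes of charge $1$ are $p$ and the $e_{a,0}$, of degree at most $1$, and the $e_{b,2}$, of degree greater than $1$. Let $\widetilde Z$ be a small ball about $0$ in their span, and let $Z\subset\widetilde Z$ be its part in the span of $p$ and the $e_{a,0}$. Lemma \ref{rigid} will show that this is the $Z$ of the introduction. We shrink both when necessary. By (\ref{select}):
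\begin{itemize}
\item on $\widetilde Z$ the product is graded by charge, and $E$ has charge $1$;
\item on $Z$ we have $H^{\le d}*H^{\le d'}\subset H^{\le d+d'}$, and $E\in H^{\le1}$.
\end{itemize}

It follows that on $\widetilde Z$ the eigenvalue of $U$ on $\varepsilon_{\rho,\zeta}$ has the form $\zeta u_\rho$, with $u_\rho(0)=3$. The differentials $du_\rho$ at $0$ are the central characters of $G$, so the $u_\rho$ are coordinates on $\widetilde Z$. They are pairwise distinct as functions on $Z$: central characters that agree on junior classes also agree, by complex conjugation, on senior ones.

\subsection{The Second Structure Connection}

For $I(w,t)\in H$ and $t\in\widetilde Z$, consider the flat system \cite{Du}
\begin{equation}\label{ssc}
(w-U)\,\partial_wI=-\mu I,\qquad\partial_\beta I=-e_\beta*\partial_wI .
\end{equation}
Equivalently, $dI=-\sum_\nu d\log(w-\zeta u_\rho)\,(\varepsilon_\nu,\mu I)\varepsilon_\nu$. Let $\Sol$ be the space of solutions near $w=0$. The skew form
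$$\langle I,I'\rangle=-2\pi i\,(I,\mu I')$$
is constant, and its kernel consists of the constant solutions $H^1$. For $e\in H$ put $\varpi_e(I)=(I(w,t),e)$. The first equation in (\ref{ssc}) reads
\begin{equation}\label{ssc2}
\partial_w\varpi_{(w-U)e}=\varpi_{(1+\mu)e}.
\end{equation}
The charge grading gives an action of $\mu_3$ on $\Sol$ that preserves the form:
$$(\Theta_\zeta I(w),e_\alpha)=\zeta^{k_\alpha-1}(I(\zeta^{-1}w),e_\alpha).$$
Thus $w^{1-k}\varpi_e$ is invariant when $e$ has charge $k$.

\begin{lem}\label{local}
For $\nu=(\rho,\zeta)$ there is a unique solution $\delta_\nu$, holomorphic near $(w,t)=(3\zeta,0)$, with value $\varepsilon_\nu$ at that point. It equals $\varepsilon_\nu$ all along $w=\zeta u_\rho$. For fixed $\zeta$ these solutions are mutually orthogonal, and near $(3\zeta,0)$ every solution has the form
$$I=\text{holomorphic}+\frac1{2\pi i}\sum_\rho\langle\delta_{\rho,\zeta},I\rangle\log(w-\zeta u_\rho)\,\delta_{\rho,\zeta}.$$
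\end{lem}

\begin{proof}
The divisors $w=\zeta u_\rho$ cross normally, so by flatness the residues $-(\varepsilon_\nu,\mu\,\cdot)\varepsilon_\nu$ commute at $(3\zeta,0)$. They have square zero and independent images, so all their products vanish. As $\mu\varepsilon_\nu\ne0$, this gives $(\varepsilon_\nu,\mu\varepsilon_{\nu'})=0$ there.

A flat logarithmic connection with nilpotent residues is locally gauge equivalent to the one with constant residues. This gives $\delta_\nu$, the orthogonality and the expansion. The residue along $w=\zeta u_\rho$ is the restriction of $-(\delta_\nu,\mu\,\cdot)\delta_\nu$. So $\delta_\nu=\pm\varepsilon_\nu$ there, and the sign is $+$ by continuity.
\end{proof}

We continue $\delta_\nu$ radially to $w=0$. By (\ref{idem}), $\delta_{\rho,\zeta}=\Theta_\zeta\delta_{\rho,1}$.

\section{The Mirror Family}\label{secM}

\subsection{Monodromy}

\begin{prop}\label{mono}
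The $\delta_\nu$ span $\Sol/H^1$, and their pairings are given by (\ref{mckay}). Hence for $t\in\widetilde Z$ the local system of solutions modulo $H^1$ is $\Lambda_{u(t)}\otimes\C$.
\end{prop}

\begin{proof}
We may take $t=0$, where $Ue_{h,l}=3e_{h,l+1}$ with $l$ read modulo $3$. A solution orthogonal to all $\delta_\nu$ is entire by Lemma \ref{local}, hence polynomial. If it has degree $n$, its leading coefficient $e$ satisfies $\mu e=-ne$. For $n=1$ we get $e\in H^0$, and the next coefficient forces $Ue$ into the image of $\mu$. This is impossible, since $0\ne Ue\in H^1$. So the solution lies in $H^1$, which proves the first claim.

The system splits into blocks $\Sol_h$ of rank three, on which only the $\varpi_{e_{h,l}}$ are nonzero. The block $\Sol_h$ pairs only with $\Sol_{h^{-1}}$. Let $\varphi_h\in\Sol_h$ be holomorphic at $w=3$, with its three components equal to $1/\sqrt3$ there. By (\ref{idem}),
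\begin{equation}\label{blocks}
\delta_{\rho,\zeta}=\sum_h\frac{\chi_\rho(h)}{|C(h)|}\Theta_\zeta\varphi_h,\qquad\Theta_\zeta\varphi_h=\sum_\rho\chi_\rho(h^{-1})\delta_{\rho,\zeta}.
\end{equation}
So the monodromy around $w=3$ acts on $\Sol_h$ by
$$T(I)=I+|C(h)|^{-1}\langle\varphi_{h^{-1}},I\rangle\varphi_h .$$

By (\ref{ssc2}) the three functions $w^{1-k_{h,l}}\varpi_{e_{h,l}}$ satisfy a system in the variable $w^3$. It has a simple pole at infinity with triangular residue, and exponents $(d_{h,l}-k_{h,l})/3=-\theta_{l+1}$. Its monodromy along a large counterclockwise circle is $\Theta_\omega^{-1}T$, which therefore has trace $\chi_V(h^{-1})$. Evaluation at $w=0$ shows that $\Theta_\omega^{-1}$ has trace zero. Hence
\begin{equation}\label{trace}
\langle\varphi_{h^{-1}},\Theta_\omega^{-1}\varphi_h\rangle=|C(h)|\,\chi_V(h^{-1}).
\end{equation}
Substituting in (\ref{blocks}) gives $\langle\delta_{\rho,1},\delta_{\rho',\omega^{-1}}\rangle=\dim\Hom_G(\rho',V\otimes\rho)$. The rest of (\ref{mckay}) follows from symmetry and Lemma \ref{local}.
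\end{proof}

\subsection{Behaviour at Infinity}

Write $w=\xi^{-n}$, where $n$ is a common denominator of the $d_\alpha$.

\begin{lem}\label{growth}
Over $Z$ the monodromy around $\xi=0$ is unipotent, and the sections $w^{1-d_\alpha}\varpi_{e_\alpha}$ form a frame of Deligne's extension there. In particular $\varpi_{e_\alpha}(I)=O(|w|^{d_\alpha-1+\epsilon})$ in sectors, uniformly in $t\in Z$.
\end{lem}

\begin{proof}
The operators $U$ and $e_\beta*$, for $e_\beta$ tangent to $Z$, raise degree by at most $1$. So $\widetilde U=w^{\mu-1}Uw^{-\mu}$ and $\widetilde C_\beta=w^{\mu-1}(e_\beta*)w^{-\mu}$ are polynomial in $\xi$. The vector $\widetilde I=w^\mu I$ satisfies
$$w\partial_w\widetilde I=-\widetilde U(1-\widetilde U)^{-1}\mu\widetilde I,\qquad\partial_\beta\widetilde I=\widetilde C_\beta(1-\widetilde U)^{-1}\mu\widetilde I .$$
At $\xi=0$ the operator $\widetilde U$ raises degree by exactly $1$. So this system is logarithmic with nilpotent residue.
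\end{proof}

\begin{lem}\label{rigid}
Let $t\in\widetilde Z$ and $0\le d<1$. Let $\vartheta$ be a holomorphic section of $\Hom(\Lambda_{u(t)},\cO)$ that has logarithmic growth at the finite singular points and is $O(|w|^{d-1+\epsilon})$ at infinity for all $\epsilon>0$. Then $\vartheta=\varpi_e$ for a constant $e\in H^{\le d}$. If $\vartheta$ is primitive, then $e\in\C\one$ and $t\in Z$.
\end{lem}

\begin{proof}
Write $\vartheta(I)=(I(w),e(w))$. By Lemma \ref{local}, $e(w)$ has logarithmic growth at the finite singular points, so it is entire. At infinity there is a fundamental solution in Levelt form
$$(1+X_1/w+\cdots)\,w^{-\mu}\,w^{\mathsf n_1+\mathsf n_2},$$
where $\mathsf n_j$ raises degree by $j$. Its inverse is $O(|w|^{1+\epsilon})$. So $e(w)=O(|w|^{d+2\epsilon})$, and $e$ is constant. Column by column, the growth condition says
\begin{equation}\label{col}
(e,\ e_\beta+X_1e_\beta/w+\cdots)\,w^{1-d_\beta}=O(|w|^{d-1+\epsilon}).
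\end{equation}
The leading term gives $(e,e_\beta)=0$ for $d_\beta<2-d$, that is, $e\in H^{\le d}$.

Suppose $\vartheta$ is primitive. Then $e\in H^0$ has charge $0$. The space $H^0$ is spanned by the $e_{h,0}$ with $h$ scalar, and these have distinct charges. So we may take $e=\one$. Now (\ref{col}) gives $(\one,X_1e_\beta)=0$ for $d_\beta<1$. The first step of the recursion for the Levelt form is
$$X_1+X_1\mu-\mu X_1=U\mu+\mathsf n_1 .$$
Apply this to $e_\beta$ with $d_\beta<1$ and pair with $\one$. The result is $(\one,X_1e_\beta)=(E,e_\beta)$. So $E\in H^{\le1}$, which means $t\in Z$.
\end{proof}

\subsection{Positivity}

Over $Z$, let $F\subset\Hom(\Lambda_u,\cO)$ be the subbundle spanned by the $\varpi_e$ with $e\in H^{<1}$. It is Lagrangian. Indeed, the form dual to $\langle\,,\rangle$ is a multiple of $(e,\mu^{-1}e')$, and $H^{<1}$ is isotropic of half the dimension of $H^{\ne1}$. Let $\hh(\vartheta,\vartheta')=i\langle\vartheta,\overline{\vartheta'}\rangle$ be the Hermitian form of Riemann's bilinear relations, with (\ref{mckay}) as intersection form.

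\begin{prop}\label{pos}
After shrinking $Z$, the form $\hh$ is positive definite on $F$ for all $t\in Z$ and all nonsingular $w$.
\end{prop}

\begin{proof}
\textbf{Step 1: $t=0$.} By (\ref{blocks}), complex conjugation exchanges $\Theta_\zeta\varphi_h$ and $\Theta_\zeta\varphi_{h^{-1}}$. So $\hh$ is block diagonal. By (\ref{trace}) the block of $h$ depends, up to a positive factor, only on the eigenvalues of $h$. We may therefore assume that $G$ is cyclic and diagonal.

Let $\mathsf L\subset\Q^3$ be the lattice of vectors $\bn$ with $\mathrm{diag}(e^{2\pi in_j})\in G$. The spectrum of $\C[\mathsf L/\Z(1,1,1)]$ is a finite \'etale cover of the torus $X_1X_2X_3=1$. On it consider $W=X_1+X_2+X_3$, the curves $\Sigma_w=W^{-1}(w)$, and the forms
$$\eta_\bn=X^\bn\,d\log X_1\wedge d\log X_2/dW .$$
Apply the Gelfand-Leray formula to the vector fields $X_j\partial_{X_j}-X_{j'}\partial_{X_{j'}}$ and sum over $j$. With $|\bn|=\sum n_j$ this gives
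$$\partial_w\oint(w-3X_{j'})\eta_\bn=(|\bn|-3n_{j'})\oint\eta_\bn .$$
Attach to $e_{h,l}$ the vector $\bn$ obtained from the exponents of $h$ by adding $1$ to $\theta_1,\dots,\theta_l$, and let $j'$ be the position of $\theta_{l+1}$. The identity becomes (\ref{ssc2}). So the periods of every cycle on $\Sigma_w$ form a solution.

The critical points of $W$ are given by $X^\bn=\zeta^{|\bn|}\chi_\rho(\bn)$. They have value $3\zeta$, and Hessian $3\zeta^2$ in logarithmic coordinates. The period of $\eta_\bn$ on a vanishing cycle therefore tends to $2\pi\zeta^{|\bn|-1}\chi_\rho(\bn)/\sqrt3$, for a suitable orientation. By (\ref{idem}) the vanishing cycles give the solutions $\delta_\nu$, up to one common factor. Comparing the Picard-Lefschetz formula with Lemma \ref{local}, we see that their intersection numbers are $\langle\delta_\nu,\delta_{\nu'}\rangle$.

At the puncture of the cubic where $X_j\to0$, the form $\eta_\bn$ has order $3n_j-|\bn|\ge-d_{h,l}$. So for $d_{h,l}<1$ it is square integrable, hence holomorphic on the compactification of $\Sigma_w$. A cycle orthogonal to all vanishing cycles gives a single-valued solution, which lies in $H^1$. So these forms have no periods on it, and their classes are Poincar\'e dual to combinations of vanishing cycles. Therefore $\hh$ is a positive multiple of $i\int\eta\wedge\bar\eta$ on $F$, and is positive definite.

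\textbf{Step 2: small $t$.} Positivity persists on compact sets of nonsingular $w$. It remains to treat neighbourhoods of $(3\zeta,0)$ and $(\infty,0)$. By Lemmas \ref{local} and \ref{growth}, $F$ has there a frame spanning a subbundle of Deligne's extension. Its period matrix is
$$\Pi_0\exp\Big(\frac1{2\pi i}\sum_j\mathsf N_j\log f_j\Big),$$
with $\Pi_0$ holomorphic. The $f_j$ are the functions $w-\zeta u_\rho$ in the first case, and the single function $\xi$ in the second. We have $\mathsf N_j\mathsf N_{j'}=0$. At $3\zeta$ this is Lemma \ref{local}. At infinity it holds because Step 1 gives a polarized variation of weight one at $t=0$. Hence
$$\hh=\hh_0-\sum_j\log|f_j|\,\hh_j$$
with $\hh_0$ and $\hh_j$ continuous.

Each $\hh_j$ is the pullback by $\Pi_0$ of a constant Hermitian form defined by $\mathsf N_j$, and this form is positive semidefinite. At $3\zeta$ it is $|\vartheta(\delta_\nu)|^2/\pi$. At infinity its sign is that of the polarization of the limit mixed Hodge structure at $t=0$ \cite{Sc}. The nilpotent orbit theorem \cite{Sc}, applied at $t=0$, shows that $\hh_0+C\sum\hh_j$ is positive definite at the centre for some $C>0$. It remains so on a neighbourhood, which we take so small that $-\log|f_j|\ge C$ for all $j$. There $\hh\ge\hh_0+C\sum\hh_j>0$.
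\end{proof}

Thus $A=F^\vee/\Lambda_u$ is a holomorphic, $\mu_3$-equivariant family of polarized abelian varieties. The $\varpi_{e_\alpha}$ with $d_\alpha<1$ are a basis of its holomorphic one-forms.

\subsection{Algebraicity}

\begin{prop}\label{alg}
Part 2 of the Main Result holds. Moreover, some nonzero algebraic one-form restricts over $\Omega$ to a multiple of $\varpi_\one$ by a function of $u$.
\end{prop}

\begin{proof}
Choose $u_*\in Z$ with distinct coordinates, so general that every polynomial over $\Qbar$ vanishing at $u_*$ vanishes on $Z$. This excludes only countably many proper analytic subsets. Let $\overline Z$ be the $\Qbar$-Zariski closure of $u_*$, so that $Z\subset\overline Z$.

By \cite[4.4.3]{De2} the pencil $w\mapsto A_{u_*,w}$ is an abelian scheme, and its polarization and $\mu_3$-action are algebraic. The forms $\varpi_{e_\alpha}$, $d_\alpha<1$, are algebraic because their periods have moderate growth \cite{De1}. All these data are defined over a finitely generated extension of $\Qbar(u_*)$ inside $\C$. Spread them out over a smooth $\Qbar$-variety $B$ with that function field. The embedding in $\C$ is a point $q_*\in B(\C)$ that lies in every nonempty open subvariety defined over $\Qbar$. After shrinking $B$ we may assume that:
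\begin{itemize}
\item the map $u:B\to\overline Z$ is smooth, and the $u_\rho^3$ are nonzero and distinct;
\item the minimal Picard-Fuchs operator in $w$ of each form specializes at every $q\in B$, with the same exponents at $\zeta u_\rho$ and $\infty$ as at $q_*$.
\end{itemize}
The second condition can be arranged because the indicial equations at the generic point have constant coefficients.

Let $q$ be near $q_*$. Then $u(q)$ is a point of $\widetilde Z$. By topological local triviality, the homology of the pencil at $q$ is $\Lambda_{u(q)}$, with its form and its $\mu_3$-action. The forms at $q$ obey the same growth bounds as at $q_*$. By Lemma \ref{rigid} each is $\varpi_e$ for some $e\in H^{<1}$, the one coming from $\varpi_\one$ is a multiple of $\varpi_\one$, and $u(q)\in Z$. So the Hodge bundle at $q$ is $F$, and the pencil at $q$ is $A_{u(q),w}$.

Since $u$ is smooth, the points $u(q)$ fill a neighbourhood of $u_*$ in $\overline Z$. Hence $Z$ and $\overline Z$ agree near $u_*$, and $\overline Z$ is the Zariski closure of $Z$. Finally, replace $B$ by a $\Qbar$-subvariety that is \'etale over $\overline Z$ and passes close to $q_*$.
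\end{proof}

We take $\Omega$ connected, and regard $K=\C(B)$ as a field of meromorphic functions on $\Omega$.

\begin{lem}\label{taylor}
After replacing $B$ by an \'etale cover of an open subset, the following hold.
\begin{enumerate}
\item[(a)] If $\vartheta$ is a $K$-rational section of Deligne's extension of $H^1_{dR}(A)$ at $w=u_\rho$, then the Taylor coefficients of $\vartheta(\delta_{\rho,1})$ at $w=u_\rho$ lie in $K$.
\item[(b)] The form $\varpi_\one$ is algebraic.
\end{enumerate}
\end{lem}

\begin{proof}
The cycle $\delta=\delta_{\rho,1}$ is a horizontal section of the dual extension. At $w=u_\rho$ the polarization identifies $\delta\otimes\delta$ with a constant multiple of the residue of the Gauss-Manin connection. So the value of $\delta$ there is $K$-rational once we adjoin a square root. The residue is nilpotent, so the differential equation determines the remaining Taylor coefficients over $K$. This proves (a).

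Let $f\varpi_\one$ be the algebraic form of Proposition \ref{alg}. By (a), Lemma \ref{local} and symmetry, $f\cdot(\varepsilon_\nu,\one)\in K$ for all $\nu$. On $Z$ we have $E-3p\in H^{<1}$, so
$$\sum_\nu(\zeta u_\rho)^2(\varepsilon_\nu,\one)^2=(E,E)=9/|G| .$$
Hence $f^2\in K$, and one more square root gives (b). All the square roots are of constant multiples of functions defined over $\Qbar$, so $B$ is still defined over $\Qbar$.
\end{proof}

\section{Proof of Main Result}\label{secP}

Lemmas \ref{local} and \ref{growth} show that $\varpi_\one$ is primitive on $Z$. Part 1 now follows from Lemma \ref{rigid} and Proposition \ref{pos}, and part 2 is Proposition \ref{alg}. For part 3 we take $\varpi=6\pi\varpi_\one$.

\subsection{Mellin Transforms}

For $t\in Z$ and $e\in H$, define $Y_e(y)\in\C^N$ by
$$Y_{e,\rho}(y)=6\pi\,\Gamma(y)\int_{u_\rho}^\infty\varpi_e(\delta_{\rho,1})\,w^{-y}\,dw,$$
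integrating radially. If $e\in H^{\le d}$ this converges for $\mathrm{Re}\,y>d$, uniformly in $t$, by Lemma \ref{growth}. Integration by parts in (\ref{ssc}) and (\ref{ssc2}) gives
\begin{equation}\label{diffY}
Y_{Ue}(y+1)=Y_{(y-1-\mu)e}(y),\qquad\partial_\beta Y_e(y)=-Y_{e_\beta*e}(y+1).
\end{equation}
The boundary terms cancel because $\delta_{\rho,1}(u_\rho)=\varepsilon_{\rho,1}$ is an eigenvector of $U$ and of $e_\beta*$, with eigenvalues $u_\rho$ and $\partial_\beta u_\rho$. Combining the two equations,
\begin{equation}\label{odeY}
\partial_\beta Y_e(y)=-Y_{(y-1-\mu)U^{-1}(e_\beta*e)}(y).
\end{equation}
Solve this linear system along rays in $Z$, and write the result as
$$Y_e(y)|_t=Y_{Q(t,y)e}(y)|_{t=0}.$$
The operator $Q$ preserves charge and is entire in $y$. Its Taylor coefficients in $t$ are polynomials in $y$. Also:
\begin{equation}\label{fixed}
\text{a covector that kills the image of $y-1-\mu$ is fixed by $Q(t,y)$.}
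\end{equation}

Put $v_\rho=3\log(u_\rho/3)$. Let $k$ be an integer and let $e$ have charge $k$. Substituting $w=u_\rho e^s$ and applying Watson's lemma, we get an expansion as $x\to+\infty$,
$$Y_{e,\rho}(3x+k)\sim\Gamma_\infty(x)\,e^{-xv_\rho}\,(f_{e,k})_\rho,\qquad f_{e,k}\in x^k\cO(Z)[[1/x]]^N .$$
It is uniform in $t$, so it may be differentiated in $t$.

Extend the exponents to all $j\in\Z$ by $\theta_{j+3}=\theta_j+1$. At $t=0$ we claim that
$$Y_{e_{h,l},\rho}(3x+k_{h,l})=\frac{\chi_\rho(h)}{|C(h)|}\prod_{j=1}^3\Gamma(x+\theta_{l+j}).$$
By (\ref{diffY}), raising $l$ by one multiplies the left side by $x+\theta_{l+1}$, and the same is true of the Gamma product. So their ratio is periodic in $x$. By (\ref{idem}) and Stirling's formula it tends to $\chi_\rho(h)/|C(h)|$, which proves the claim.

Consequently the components (\ref{comp}) of $f_{e,k}$ are
\begin{equation}\label{compf}
f^h_{e,k}=\frac1{\Gamma_h(x)}\sum_\rho\chi_\rho(h^{-1})Y_{e,\rho}(3x+k)=[Q(t,3x+k)e]_h\cdot\kappa_{h,k}(x).
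\end{equation}
Here $[\ ]_h$ is the coefficient of the unique $e_{h,l}$ of charge $k$, and
$$
\kappa_{h,k}(x)=\begin{cases}\prod_{0<j\le k-\age h}(x+\theta_j)&\text{if }k\ge\age h,\\[2pt]
\prod_{k-\age h<j\le0}(x+\theta_j)^{-1}&\text{if }k<\age h.\end{cases}
$$
All poles of $\kappa_{h,k}$ are positive. If $e\in H^{\le k}$, the integrals converge for $\mathrm{Re}\,x>0$ and these poles must cancel. In that case the components are entire in $x$ and lie in $\C[x][[t]]$.

\subsection{The $J$-function}

Take $e=\one$ and $k=0$. By (\ref{fixed}) at $y=0$ we have $f^1_{\one,0}|_{x=0}=1$. Lemma \ref{recog}(a) gives
$$f_{\one,0}=s_1,$$
and shows that $\tau(t)$ has no senior part. So (\ref{compf}) is the formula in part 3. The map $t\mapsto\tau$ converges by (\ref{lowJ}). It is an immersion because $t\mapsto v$ is one, and its source and target both have dimension $m+1$. With Lemma \ref{taylor}(b) this proves part 3.

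The whole matrix $J$ converges as well. To see this, apply Lemma \ref{recog}(b) to the vectors $f_{e_{h,0},\age h}$. Their matrix of components is $JP$, where $P$ is the identity at $t=0$ and $P_{hh'}$ is a polynomial in $x$ of degree at most $\age h'-\age h$. The inverse of $P$ obeys the same bounds. It is determined by (\ref{degJ}), which is a finite linear system with holomorphic coefficients, equal to the identity at $t=0$. So $P$ is holomorphic on $Z$. Hence so are the coefficients of the $s_h$, and $J$ is holomorphic on $Z\times\C$.

\subsection{The Central Fibre}

The space $H^1(A^0,\C)$ consists of the $\varpi_e|_{w=0}$ with $e\in H^{\ne1}$ of charge $1$. A basis is given by the $e_{c,0}$, which span the holomorphic forms, and the $e_{b,2}$. So $\dim A^0=r$. Let $\mathcal W$ be the space of vectors $(f^h)$ supported on the compact junior and senior classes, with symplectic form $\sum_c|C(c)|^{-1}df^c\wedge df^{c^{-1}}$.

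\begin{prop}\label{central}
The map $e\mapsto(f^h_{e,1}|_{x=0})$ is a flat isomorphism $H^1(A^0,\C)\to\mathcal W$, symplectic up to a constant. It takes the holomorphic forms onto the span of the columns $(J_{hc}|_{x=0})_h$.
\end{prop}

\begin{proof}
By (\ref{fixed}), $Q(t,1)$ preserves $H^{\ne1}$, so the image lies in $\mathcal W$. At $w=0$ the system (\ref{ssc}) gives $\partial_\beta\varpi_e=\varpi_{\mu U^{-1}(e_\beta*e)}$, which is (\ref{odeY}) at $y=1$. So $Q(t,1)$ is parallel transport to $t=0$. Since $\kappa_{c,1}(0)=1$ and $\kappa_{c^{-1},1}(0)=-1/\theta_1(c)$, the map is a flat isomorphism. The polarization is a constant multiple of $(e,\mu^{-1}e')$, and
$$(e_{c,0},\mu^{-1}e_{c^{-1},2})=\frac1{3\theta_1(c)|C(c)|}.$$
So the two forms are proportional at $t=0$, hence everywhere.

By Lemma \ref{recog}(b), $f_{e_{c,0},1}$ is a combination of $s_1$, $xs_1$ and the $s_a$. Its identity and noncompact junior components vanish at $x=0$. By (\ref{degJ}), only the compact columns of $J$ then contribute at $x=0$.
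\end{proof}

Take $\alpha_c$ and $\beta_c$ to be the coordinates $f^c$ and $-f^{c^{-1}}/|C(c)|$ on $\mathcal W$, rescaled by a common constant to be symplectic. By (\ref{degJ}) and (\ref{lowJ}), the normalized period matrix is $\partial_c\partial_{c'}F_0$. This proves part 4. \qed

\section{Higher Genus}\label{secG}

Set $\lambda=1$, so that $z=1/x$. Let $L$ be an algebraic closure of the field of meromorphic functions on $\Omega$, and put
$$\cH=L((1/x))^N,\qquad\cH_+=L[[1/x]]^N,\qquad M=\bigoplus_hL[x]\,s_h\subset\cH .$$
The group $\Aut(L/K)$ acts on coefficients, with fixed field $K$. We call an object \emph{rational} if it is invariant under this group. The vector $s_1=f_{\one,0}$ is rational by Lemma \ref{taylor}.

Put $[f,f']=\sum_\rho f_\rho(-x)f'_\rho(x)$. The coefficient of $x$ in this pairing is Givental's symplectic form. Let $n_h=\age h+\age h^{-1}=3-\dim V^h$. The symplectic property of $R$, and (\ref{comp}), give
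\begin{align}
[s_h,s_{h'}]&=\frac{(-1)^{\age h}x^{n_h}}{|C(h)|}\,\delta_{h',h^{-1}},\label{pair1}\\
[f,f']&=\sum_h\frac{(-1)^{\age h}x^{n_h}}{|C(h)|}\,f^h(-x)\,f'^{\,h^{-1}}(x).\label{pair2}
\end{align}

\subsection{The Shift Operator}

\begin{lem}\label{lattice}
The modules $M$ and $\cN'=\{f\in M:f^1(0)=0\}$ are rational.
\end{lem}

\begin{proof}
Define
$$(\sh f)_\rho(x)=\frac{\Gamma_\infty(x+1)}{\Gamma_\infty(x)}\,e^{-v_\rho}f_\rho(x+1),$$
expanding the first factor as $x^3(1+O(1/x))$. The operator $\sh$ is rational, since $e^{-v_\rho}=27/u_\rho^3$. On components it acts by
$$(\sh f)^h(x)=\prod_j(x+\theta_j(h))\,f^h(x+1).$$
By Lemma \ref{recog}(b), $\sh M\subset M$, and the matrix of $\sh$ in the basis $s_h$ has determinant of degree at most $3N$. This determinant is therefore a nonzero scalar multiple of $\prod_{h,j}(x+\theta_j(h))$. Writing $M_{(x_0)}$ for the localization at $x_0\in L$, we get
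\begin{equation}\label{shiftloc}
M_{(x_0)}=\sh^n(M_{(x_0+n)})\qquad\text{for all }n\ge0\text{ and }x_0\notin\Q_{\le0}.
\end{equation}

The $e^{-v_\rho}$ are distinct and the leading coefficients of $s_1$ are nonzero. So the rational vectors $s_1,\sh s_1,\dots,\sh^{N-1}s_1$ are independent, by Vandermonde, and $M\otimes L(x)$ is rational. Let $\phi\in\Aut(L/K)$. Then $\phi M$ is a second lattice in $M\otimes L(x)$, so it agrees with $M$ away from finitely many points. It also satisfies (\ref{shiftloc}). Taking $n$ large, we see that the two lattices agree at every $x_0\notin\Q_{\le0}$.

For $x_0\in\Q_{<0}$, (\ref{pair1}) shows that $M_{(x_0)}$ is dual to $M_{(-x_0)}$, so it is rational. The lattice $(\sh M)_{(0)}=\sh(M_{(1)})$ is rational, and it is defined by the conditions $f^h=O(x^{3-n_h})$ at $x=0$. By (\ref{pair2}), $M_{(0)}$ is dual to $x^{-3}(\sh M)_{(0)}$. Hence $\phi M=M$. Finally, $\cN'=\{f\in M:x^2f\in(\sh M)_{(0)}\}$.
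\end{proof}

\subsection{The Propagator}

Consider the Lagrangian complement to $\cH_+$
$$\cN=\bigoplus_hx^{1-\age h}L[x]\,s_h=R^{-1}\Big(\bigoplus_hz^{-1}L[z^{-1}]\one_h\Big).$$
By (\ref{degJ}), $\cN'=xL[x]s_1\oplus\bigoplus_{h\ne1}L[x]s_h$. Let $\cN''$ be the symplectic orthogonal of $\cN'$. By (\ref{pair1}),
$$\cN=\cN'\oplus\bigoplus_bL\,x^{-1}s_b,\qquad\cN''=\cN\oplus\mathcal F,\qquad\mathcal F=\bigoplus_cL\,x^{-1}s_c=\cN''\cap\cH_+ .$$
The spaces $\cN'$, $\cN''$ and $\mathcal F$ are rational. So $\cN$ is specified, relative to rational data, by one Lagrangian in the $2r$-dimensional space $\cN''/\cN'$.

\begin{lem}\label{derham}
There is a rational isomorphism $H^1_{dR}(A^0)\otimes_KL\to\cN''/\cN'$, symplectic up to a constant, which takes the Hodge bundle to $\mathcal F$ and $\ell_0$ to $\cN/\cN'$.
\end{lem}

\begin{proof}
Multiplication by $x$ embeds $\cN''/\cN'$ in $M/xM$, and taking components at $x=0$ identifies the image with $\mathcal W\otimes L$. By (\ref{pair1}) and the symmetry of $\partial_c\partial_{c'}F_0$, this identification is symplectic up to sign. It takes $\cN/\cN'$ to the subspace where all $f^c$ vanish. So Proposition \ref{central} gives everything except rationality.

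A $K$-rational class in $H^1_{dR}(A^0)$ is the value at $w=0$ of a $\mu_3$-invariant section $\vartheta$ of Deligne's extension over $\mathbb A^1_K$. By moderate growth, $\vartheta=\sum_{n\ge0}w^n\varpi_{e_n}$ is a finite sum, with $e_n\in H^{\ne1}\otimes L$ of charge $1-n$. Divide
$$6\pi\,\Gamma(3x+1)\int_{u_\rho}^\infty\vartheta(\delta_{\rho,1})\,w^{-3x-1}dw$$
by $\Gamma_\infty(x)e^{-xv_\rho}$ and expand. The result is
$$f_{e_0,1}+\sum_{n\ge1}3x(3x-1)\cdots(3x-n+1)\,f_{e_n,1-n},$$
and it is rational by Lemma \ref{taylor}(a). The functions $\kappa_{h,k}$ have no pole at $0$. So after clearing their denominators, Lemma \ref{recog}(b) puts each $f_{e_n,1-n}$ in $M_{(0)}$. Hence the class of $f_{e_0,1}$ in $M/xM$ is rational.
\end{proof}

\begin{proof}[Proof of the Modularity Theorem]
By Theorem \ref{qrr}, $F_g$ is given by Givental's finite sum over stable graphs of genus $g$ \cite{Gi,Te}. The vertex terms are polynomials in the coefficients of $R^{-1}\one=s_1$ and the inverses of its leading coefficients, so they are rational. Each edge carries the kernel
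$$\mathsf V(z,z')=\frac{1-R^{-1}(z)R^{-1}(z')^{T}}{z+z'} .$$
All these terms are holomorphic on $Z$, so $F_g$ converges.

Up to a sign convention, $\mathsf V$ is the symmetric tensor that presents $\cN$ as a graph over $z^{-1}L[z^{-1}]^N$. Let $\ell$ be any Lagrangian complement to $\mathcal F$ in $\cN''/\cN'$. Its preimage in $\cN''$ is again a Lagrangian complement to $\cH_+$, with a kernel $\mathsf V_\ell$. The difference of the two graph maps is symmetric and takes values in $\cN''\cap\cH_+=\mathcal F$. Thus
$$\mathsf V_\ell=\mathsf V+\sum_{c,c'}S^{cc'}\,R^{-1}\one_c\otimes R^{-1}\one_{c'},$$
where the $S^{cc'}$ are affine coordinates on the space of such $\ell$.

Define $\mathsf F_g(\ell)$ to be the graph sum with $\mathsf V_\ell$ on the edges. A stable graph has at most $3g-3$ edges, which bounds the degree. The construction commutes with $\Aut(L/K)$. So by Lemma \ref{derham}, $\mathsf F_g$ is a rational function on $\mathcal P$, and $\mathsf F_g(\ell_0)=F_g$.

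Differentiating at $S=0$ cuts one edge and replaces it by two legs carrying $R^{-1}\one_c$ and $R^{-1}\one_{c'}$. These are the legs that compute $\partial_c$ and $\partial_{c'}$ in Givental's formula. The nonseparating and the separating edges give the two terms of the anomaly equation.
\end{proof}

\section{Table of Examples}\label{secT}

The dimension of $A$ is the number of pairs $(h,l)$ with $d_{h,l}<1$, so it can be read from the eigenvalues.

\begin{center}
\begin{tabular}{|l|c|c|c|c|}\hline
$G$ & $|G|$ & $\dim Z$ & $\dim A$ & $\dim A^0$\\ \hline
scalar group $\Z_3$ & 3 & 2 & 3 & 1\\
$\Z_7\rtimes\Z_3$ & 21 & 4 & 4 & 1\\
Heisenberg group & 27 & 10 & 3 & 1\\
icosahedral group & 60 & 5 & 4 & 0\\
Klein's simple group & 168 & 5 & 6 & 1\\
Valentiner group & 1080 & 12 & 15 & 5\\ \hline
\end{tabular}
\end{center}

For the scalar group $\Z_3$ everything is explicit. Here $\cS=\PP^2\times B\Z_3$, and along the line $t\,e_{\omega,0}$ we have $u_\rho=3+\chi_\rho(\omega)t$. The pencil $A$ is a product of three translates of the elliptic pencil $X_1+X_2+X_3=w$, $X_1X_2X_3=1$. Expanding the integral of the Main Result in $t$ gives, for $j=0,1,2$,
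$$J_{\omega^j}=\sum_{n\equiv j\ (3)}\frac{(-t)^n}{n!}\,\frac{\Gamma(x+n/3)^3}{\Gamma(x+j/3)^3},$$
which is the $I$-function of \cite{CCIT}. At $x=0$ we find $\tau_\omega=t-t^4/648+\cdots$ and $3\,\partial F_0/\partial\tau_\omega=t^2/2-t^5/405+\cdots$. Hence $\langle\omega^3\rangle=1/3$ and $\langle\omega^6\rangle=-1/27$, in agreement with the table in \cite{CC}.

\begin{thebibliography}{BCOV}
\small

\bibitem[AGV]{AGV} D. Abramovich, T. Graber, A. Vistoli, \emph{Gromov-Witten theory of Deligne-Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem[ABK]{ABK} M. Aganagic, V. Bouchard, A. Klemm, \emph{Topological strings and (almost) modular forms}, Comm. Math. Phys. 277 (2008).

\bibitem[BC]{BC} A. Bayer, C. Cadman, \emph{Quantum cohomology of $[\C^N/\mu_r]$}, Compos. Math. 146 (2010).

\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, \emph{Kodaira-Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).

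\bibitem[BM]{BM} A. Brini, J. Ma, \emph{Integral and higher-genus quantum McKay correspondence in type D}, arXiv:2610.22359.

\bibitem[BMS]{BMS} A. Brini, J. Ma, I. Strachan, \emph{Dubrovin duality and mirror symmetry for ADE resolutions} (2025).

\bibitem[BG1]{BG1} J. Bryan, A. Gholampour, \emph{Hurwitz-Hodge integrals, the $E_6$ and $D_4$ root systems, and the crepant resolution conjecture}, Adv. Math. 221 (2009).

\bibitem[BG2]{BG2} J. Bryan, A. Gholampour, \emph{The quantum McKay correspondence for polyhedral singularities}, Invent. Math. 178 (2009).

\bibitem[CC]{CC} C. Cadman, R. Cavalieri, \emph{Gerby localization, $\Z_3$-Hodge integrals and the GW theory of $[\C^3/\Z_3]$}, arXiv:0705.2158.

\bibitem[CCIT]{CCIT} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{Computing genus-zero twisted Gromov-Witten invariants}, Duke Math. J. 147 (2009).

\bibitem[CI1]{CI1} T. Coates, H. Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).

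\bibitem[CI2]{CI2} T. Coates, H. Iritani, \emph{Gromov-Witten invariants of local $\PP^2$ and modular forms}, arXiv:1804.03292.

\bibitem[Co]{Co} G. Cotti, \emph{Degenerate Riemann-Hilbert-Birkhoff problems, semisimplicity, and convergence of WDVV-potentials}, Lett. Math. Phys. 111 (2021), arXiv:2011.04498.

\bibitem[De1]{De1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[De2]{De2} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Du]{Du} B. Dubrovin, \emph{On almost duality for Frobenius manifolds}, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).

\bibitem[FLM]{FLM} B. Fang, Z. Lan, J. Ma, \emph{Involution-equivariant topological recursion and mirror symmetry for the affine binary dihedral Calabi-Yau threefold}, arXiv:2607.07355.

\bibitem[FLZ]{FLZ} B. Fang, C.-C. M. Liu, Z. Zong, \emph{On the remodeling conjecture for toric Calabi-Yau 3-orbifolds}, J. Amer. Math. Soc. 33 (2020).

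\bibitem[Gi]{Gi} A. Givental, \emph{Gromov-Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[Hu]{Hu} X. Hu, \emph{The quantum McKay correspondence for singularities of type D}, arXiv:1207.4545.

\bibitem[Ir]{Ir} H. Iritani, \emph{Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.

\bibitem[IK]{IK} H. Iritani, Y. Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem[JK]{JK} T. Jarvis, T. Kimura, \emph{Orbifold quantum cohomology of the classifying space of a finite group}, Contemp. Math. 310 (2002).

\bibitem[LZ]{LZ} Z. Lan, Z. Zong, \emph{Twisted equivariant Gromov-Witten theory of the classifying space of a finite group}, arXiv:2309.01473.

\bibitem[LP]{LP} H. Lho, R. Pandharipande, \emph{Crepant resolution and the holomorphic anomaly equation for $[\C^3/\Z_3]$}, arXiv:1804.03168.

\bibitem[Mi]{Mi} T. Milanov, \emph{The period map for quantum cohomology of $\PP^2$}, arXiv:1706.04323.

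\bibitem[Sc]{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Si]{Si} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62 (1997).

\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[TW]{TW} J. Tian, Y.-N. Wang, \emph{5D and 6D SCFTs from $\C^3$ orbifolds}, arXiv:2110.15129.

\bibitem[TR]{TR} \emph{Topological recursion, crepant transformation conjecture, and holomorphic anomaly equations}, arXiv:2612.45979.

\bibitem[Ts]{Ts} H.-H. Tseng, \emph{Orbifold quantum Riemann-Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).

\bibitem[Zo]{Zo} Z. Zong, \emph{Equivariant Gromov-Witten theory of GKM orbifolds}, arXiv:1604.07270.

\end{thebibliography}

\end{document}
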